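\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\eps{\varepsilon}
\def\qed{\hfill$\Box$\medskip}
\def\proof{\noindent{\bf Proof. }}
\newcommand{\step}[1]{\medskip{\it #1}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\begin{document}
\title{\bf Topology of level sets for elliptic problems in convex domains: a flexibility theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the Dirichlet problem for $\Delta u+f(u)=0$, with $f>0$, in smooth uniformly convex domains of $\R^N$, $N\ge3$. We prove that the trace of the energy minimizer on a hyperplane can reproduce, up to scaling and with arbitrary precision in $C^1$, any function whose Laplacian is convex, and in particular any harmonic function. The minimizer is unique and strictly stable. One can require in addition either that $f$ be arbitrarily close to a linear function, or that the domain be arbitrarily close to a ball in the $C^\infty$ topology. As a consequence, the Betti numbers $b_0,\dots,b_{N-2}$ of a single superlevel set can all be arbitrarily large, whereas $b_{N-1}$ vanishes for every solution. In particular, superlevel sets can have arbitrarily many handles in dimension three.
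\end{abstract}

\section{Introduction and main results}

We study the shape of the solutions of
\begin{equation}\label{pb}
\left\{\begin{array}{rcll}
\Delta u+f(u)&=&0&\hbox{in }\Omega,\\
u&=&0&\hbox{on }\partial\Omega,\\
u&>&0&\hbox{in }\Omega,
\end{array}\right.
\end{equation}
where $\Omega\subset\R^N$ is a bounded convex domain and $f:[0,+\infty)\to(0,+\infty)$ is smooth. The question is how much of the geometry of $\Omega$ passes to the superlevel sets $\{u>c\}$.

These sets are convex for the torsion function, for the first eigenfunction and for sublinear powers \cite{ML,BL,Ke}, and Lions \cite[Remark 3]{Li} suggested that the same holds for general $f$. Hamel, Nadirashvili and Sire \cite{HNS} disproved this in the plane. They left open the case of stable solutions, which had also been raised by Brezis \cite{Br}. Zhang \cite{Z1} has recently shown that even the minimal solution of the Gelfand problem may have a nonconvex superlevel set; see also the survey \cite{Z2}.

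In these counterexamples the superlevel sets are still topological discs, and such weaker properties have been expected to hold in all convex domains (see the introductions of \cite{GG,DG}). There is good evidence for this. If $\Omega$ is symmetric with respect to $N$ orthogonal hyperplanes, then every solution has star-shaped superlevel sets \cite{GNN}. In smooth convex planar domains, semi-stable solutions have a single critical point, by the theorem of Cabr\'e and Chanillo \cite{CC} and its extension in \cite{DGM}. Results of the same kind hold in higher dimensions under rotational symmetry \cite{CC,DJJY}. The solutions with many maxima found in \cite{GG,DG} live in nonconvex domains.

We show that, in every dimension $N\ge3$, convexity of the domain gives no control on the homology of the superlevel sets beyond the one that follows from superharmonicity. This is so even for the global minimizer of the energy
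$$\E(u)=\int_\Omega\Big(\frac{|\nabla u|^2}{2}-F(u)\Big),\qquad u\in H^1_0(\Omega),\qquad F(s)=\int_0^sf.$$
Here $f$ is extended by $f(0)$ on $(-\infty,0)$, so that minimizers are positive and solve (\ref{pb}). The reason behind this fact is an approximation theorem of Runge type, which is our first result.

Points of $\R^N$ are written $(X,z)\in\R^{N-1}\times\R$, and $B_r$ is the open ball of radius $r$ centered at the origin, in a dimension which is clear from the context. A solution $u$ is \emph{strictly stable} if the first Dirichlet eigenvalue of $-\Delta-f'(u)$ is positive.

\begin{theo}\label{th1}
Let $N\ge3$ and $\eta\in(0,1)$. Let $p$ be a $C^2$ function in $B_2\subset\R^{N-1}$ such that $\Delta p$ is convex. Then there are a $C^\infty$ bounded uniformly convex domain $\Omega\subset\R^N$, symmetric with respect to $\{z=0\}$, and a $C^\infty$ function $f$ with
$$0<f(0)\le\eta\quad\hbox{and}\quad|f'-1|\le\eta\ \hbox{ on }[0,+\infty),$$
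for which the following hold.
\begin{itemize}
\item[(i)] The energy $\E$ has a unique minimizer $u$, and $u$ is a strictly stable solution of $(\ref{pb})$.
\item[(ii)] There are $X_0\in\R^{N-1}$, $c\in\R$ and $r,\kappa>0$ such that $(X_0+r\overline{B_1})\times\{0\}\subset\Omega$ and
\begin{equation}\label{copy}
\Big\|\frac{u(X_0+r\,\cdot\,,0)-c}{\kappa}-p\Big\|_{C^1(\overline{B_1})}<\eta.
\end{equation}
\end{itemize}
\end{theo}

Every polynomial on $\R^{N-2}$ is the trace of a harmonic polynomial on $\R^{N-1}$. Hence, along an affine subspace of codimension two, the minimizer can reproduce any continuous function.

The nonlinearity in Theorem \ref{th1} is increasing, and it is close to that of the eigenvalue problem, whose positive solutions are log-concave. The domain, on the other hand, is very flat. The second result shows that this is not essential if $f$ is allowed to be non-monotone.

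\begin{theo}\label{th2}
Let $N$, $\eta$ and $p$ be as in Theorem $\ref{th1}$. There is a $C^\infty$ bounded uniformly convex domain $\Omega_0\subset\R^N$, symmetric with respect to $\{z=0\}$, such that, for every $\tau>0$, conclusions {\rm(i)} and {\rm(ii)} hold in
$$\Omega=B_1+\tau\,\Omega_0$$
for some bounded positive $C^\infty$ function $f$.
\end{theo}

The support function of $B_1+\tau\Omega_0$ tends to $1$ in $C^\infty$ as $\tau\to0$. In the ball itself, all solutions are radially decreasing, whatever $f$ may be \cite{GNN}.

We now turn to the topological consequences. By a \emph{region} we mean the closure of a bounded open set with smooth boundary; it need not be connected. The Betti numbers $b_i$ are taken with rational coefficients.

\begin{theo}\label{th3}
Let $N\ge3$, let $m\ge1$ be an integer, and let $M\subset\R^{N-1}$ be a region with connected complement. In each of the two settings of Theorems $\ref{th1}$ and $\ref{th2}$, one can choose $\Omega$ and $f$ so that {\rm(i)} holds and some superlevel set $S=\{u>c\}$ has the following properties:
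\begin{itemize}
\item[(a)] a union of connected components of $S$ is homeomorphic to ${\rm int}(M)\times(-1,1)$;
\item[(b)] $b_{N-2}(S)\ge m$.
\end{itemize}
In particular, one can have $b_i(S)\ge m$ simultaneously for all $i=0,\dots,N-2$.
\end{theo}

\begin{rem}{\rm The range of indices is optimal. Let $u$ be any solution of (\ref{pb}), extended by $0$. Since $u$ is superharmonic in $\Omega$, the set $\{u\le c\}$ has no compact component, and Alexander duality gives $b_{N-1}(\{u>c\})=0$. The restriction $N\ge3$ is optimal too, since all three theorems fail for $N=2$ by \cite{CC}.}
\end{rem}

\begin{rem}{\rm We do not claim that $f$ is convex, or that $u$ is the minimal solution. Nor do we know whether a superlevel set in a convex domain of $\R^3$ can be knotted. The sets constructed here are thickenings of subsets of a hyperplane.}
\end{rem}

Let us describe the proof of Theorem \ref{th1}. Most of it deals with the auxiliary equation $\Delta a=W(X)+\Phi'(a)$ in $\R^{N-1}$, where $W$ is \emph{convex}. This equation governs flat convex domains of $\R^N$ whose thickness is a small concave perturbation of a constant. The main point is to create, inside this problem, a flat piece of hypersurface on which arbitrary Dirichlet data can be imposed. The hypersurface is the free boundary of a phase of very large amplitude. Along it lies a transition layer which has a continuum of positions of equal energy. A small perturbation of $W$, which keeps $W$ convex, selects any prescribed position in each cell of a Voronoi tessellation, and the position of the layer determines the data. Runge's approximation then gives the result.

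Several ingredients come from earlier work. Counterexamples in long domains, built from one-dimensional profiles, appear in \cite{HNS,Wa,Z1}. That a varying thickness acts as a potential is well known in spectral theory \cite{BF,FS}, and convex potentials are converted into convex domains by adding dimensions in \cite{dD}. Runge's theorem is used to prescribe level sets in \cite{EP}, and perturbations by solutions of the linearized equation are used in \cite{GG,DG}. In these last three papers, the domain is not constrained to be convex.

\section{Some general properties of minimizers}

We write $s_\pm=\max(\pm s,0)$. We will consider functionals
$$\int\Big(\frac{|\nabla a|^2}{2}+\F(X,a)\Big)$$
on functions with values in a closed interval $J$. The function $\F$ is locally bounded, and it is Lipschitz in its second variable on bounded intervals, uniformly in $X$. A \emph{local minimizer} in an open set is a bounded $J$-valued $H^1_{loc}$ function whose energy cannot be lowered by a compactly supported $J$-valued modification. Three standard facts will be used repeatedly.

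\smallskip\noindent{\it Regularity.} Comparing a local minimizer $a$ with the projections on $J$ of $a\pm t\zeta$, one sees that $|\Delta a|$ is bounded by the Lipschitz constant of $\F$ near the range of $a$. Hence $a$ satisfies interior $C^{1,\alpha}$ estimates. They hold up to any flat part of the boundary on which $a$ is continuous and constant, and $a$ is then also minimal for modifications vanishing on that part.

\smallskip\noindent{\it Compactness.} Assume that $\F_n\to\F$ locally uniformly, with uniform Lipschitz bounds. Any uniformly bounded sequence of local minimizers has a subsequence converging in $C^1_{loc}$ to a local minimizer for $\F$. Similarly, let $D_n\to D$ be bounded convex domains converging in the Hausdorff distance. Uniformly bounded minimizers in $H^1_0(D_n)$ converge along a subsequence, weakly in $H^1$ and in $C^1_{loc}(D)$, to a minimizer in $H^1_0(D)$. This follows by comparison with functions of $C^\infty_c(D)$.

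\smallskip\noindent{\it Ordering.} The energies of $\min(a_1,a_2)$ and $\max(a_1,a_2)$ add up to those of $a_1$ and $a_2$. Hence, if $a_1$ and $a_2$ are minimizers in a bounded Lipschitz domain with traces $t_1\le t_2$, then $\min(a_1,a_2)$ and $\max(a_1,a_2)$ are minimizers with traces $t_1$ and $t_2$. If $J$ is bounded, there are thus a smallest and a largest minimizer with a given trace, obtained by minimizing and maximizing $\int a$ among minimizers. The largest one lies above every minimizer with a smaller trace, and the smallest one lies below every minimizer with a larger trace.

\smallskip
The first lemma compares local minimizers with one-dimensional ones. We write $X=(x,y)\in\R^{d-1}\times\R$, with $d\ge2$.

\begin{lem}\label{lem1d}
Let $J=[s_0,s_1]$ and let $\F=\F(y,s)$ be bounded. Let $a$ be a local minimizer in $\{y<1\}$, continuous up to $\{y=1\}$ and equal to $s_1$ there. Then there are local minimizers $a^\pm$ of the one-dimensional functional on $(-\infty,1)$, with $a^\pm(1)=s_1$, such that
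$$a^-(y)\le a(x,y)\le a^+(y).$$
If $\F=\F(s)$ and $a$ is a local minimizer in $\R^d$, then $a$ is bounded above by a minimum point of $\F$.
\end{lem}

\proof Let $Q_\rho=(-\rho,\rho)^{d-1}\times(-\rho,1)$ and let $v^+_\rho$ be the largest minimizer in $Q_\rho$ with trace $s_1$. Fix a Lipschitz $J$-valued trace which equals $s_0$ outside the top face, and equals $s_1$ on the top face at distance at least $1$ from its edge. Let $v^-_\rho$ be the smallest minimizer with this trace.

By the ordering property, $v^-_\rho\le a\le v^+_\rho$ in $Q_\rho$. For the same reason, if $e\in\R^{d-1}$ and $\rho'\ge\rho+|e|+1$, then
$$v^-_\rho(x,y)\le v^-_{\rho'}(x+e,y)\quad\hbox{and}\quad v^+_{\rho'}(x+e,y)\le v^+_\rho(x,y)\quad\hbox{in }Q_\rho.$$
So $v^\pm_\rho$ converge as $\rho\to+\infty$, and their limits $a^\pm$ do not depend on $x$. These limits are local minimizers, equal to $s_1$ on $\{y=1\}$. Suppose that a modification in the variable $y$ lowered the one-dimensional energy of $a^\pm$. Applying it for $|x|<\rho$ and cutting it off in $\rho<|x|<\rho+1$ would gain $c\rho^{d-1}$ at a cost $O(\rho^{d-2})$, which is impossible.

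In $\R^d$, the same argument with cubes bounds $a$ from above by a constant local minimizer. Such a constant minimizes $\F$, by the same cut-off argument.\qed

The second lemma says that a suitable nonlinearity reproduces, in an outer parallel body of $D$, the Dirichlet problem in $D$.

\begin{lem}\label{lemcollar}
Let $D\subset\R^\nu$ be a bounded convex domain, let $R>0$ and $D'=D+B_R$. Let $\F(X,s)$ be Lipschitz in $s\in\R$, uniformly in $X\in D'$, with $\F(\cdot,0)$ bounded, and let $W\ge0$ be bounded. For $\Lambda>0$, set $T=e^{\Lambda R}$, and let $b_\Lambda$ minimize
$$\int_{D'}\Big(\frac{|\nabla b|^2}{2}+\frac{\Lambda^2}{2}b_-^2+\F(X,b)+\frac{Wb^2}{2T}\Big)$$
among the functions $b\ge-T$ with $b+T\in H^1_0(D')$. Then any sequence $\Lambda\to+\infty$ has a subsequence along which $b_\Lambda$ converges in $C^1_{loc}(D)$ to a minimizer of $\int_D\big(|\nabla a|^2/2+\F(X,a)\big)$ among the nonnegative functions of $H^1_0(D)$.
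\end{lem}

\proof Let $P$ solve $\Delta P=\Lambda^2P$ in $D'$, with $P=T$ on $\partial D'$. A point of $D'\setminus D$ is within distance $R$ of a supporting hyperplane $H$ of $D'$. Comparison with $Te^{-\Lambda\,{\rm dist}(\cdot,H)}$ thus gives $P\ge1$ in $D'\setminus D$. If $X\in D$, then $0<P\le T$ in the ball of center $X$ and radius $R+{\rm dist}(X,\partial D)$. Comparison with the radial solution in this ball gives $P(X)\le C\Lambda^\nu e^{-\Lambda\,{\rm dist}(X,\partial D)}$ for $\Lambda\ge1$. Hence $\Lambda^2P\to0$ in $C^1_{loc}(D)$.

Set $\F_\Lambda=\F+Ws^2/(2T)$ for $s\ge-T$, and extend it by its value at $s=-T$ for $s\le-T$. Truncation at $-T$ lowers the resulting energy, so $b_\Lambda$ minimizes it without constraint. Note that $\partial_s\F_\Lambda\ge-C$ everywhere and that $\partial_s\F_\Lambda\le C$ for $s\le T$. After an integration by parts, $v_\Lambda=b_\Lambda+P$ is seen to minimize, in $H^1_0(D')$,
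$$\int_{D'}\Big(\frac{|\nabla v|^2}{2}+\Lambda^2Q(v,P)+\F_\Lambda(X,v-P)-\F_\Lambda(X,-P)\Big),\qquad Q(v,P)=\int_0^v\min(t,P)\,dt\ge0.$$
Therefore $-\Delta v_\Lambda+\Lambda^2\min(v_\Lambda,P)\le C$, and $v_\Lambda\le C$ by the maximum principle. For large $\Lambda$ we then have $b_\Lambda<T$, so the same expression is at least $-C$, and $v_\Lambda\ge-C\Lambda^{-2}$. It follows that $\Delta v_\Lambda$ is locally bounded in $D$, uniformly in $\Lambda$.

Comparison with $v=0$ bounds $\|\nabla v_\Lambda\|_{L^2}$ and $\Lambda^2\int Q(v_\Lambda,P)$. Along a subsequence, $v_\Lambda\to a\ge0$ weakly in $H^1$ and in $C^1_{loc}(D)$. Since $P\ge1$ outside $D$, the limit $a$ vanishes there, and $a\in H^1_0(D)$. The difference $\F_\Lambda(X,v_\Lambda-P)-\F_\Lambda(X,-P)$ is bounded by $C|v_\Lambda|$, and it tends to $\F(X,a)-\F(X,0)$ in $D$. Finally, for $0\le\zeta\in C^\infty_c(D)$ one has $\Lambda^2Q(\zeta,P)\le\Lambda^2P\zeta\to0$ uniformly. Comparing $v_\Lambda$ with $\zeta$ and passing to the limit shows that $a$ is a minimizer.\qed

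The last lemma will provide uniqueness and strict stability.

\begin{lem}\label{lemgeneric}
Let $\Omega$ be a smooth bounded domain. Let $f$ be smooth and positive, with $f(s)\le\lambda s+C$ for $s\ge0$, where $\lambda$ is smaller than the first Dirichlet eigenvalue of $\Omega$. For almost every $t>0$, the energy associated with $f+t$ has a unique minimizer, and this minimizer is strictly stable.
\end{lem}

\proof The function $e(t)=\min\big(\E(u)-t\int u\big)$ is concave, so it has a second-order expansion at almost every $t$. Fix such a $t$ and a minimizer $u$, which is a classical solution. The inequality $e(t+s)\le e(t)-s\int u$ gives $\int u=-e'(t)$. The minimum and the maximum of two minimizers are minimizers, and thus have the same integral. This proves uniqueness.

The first eigenvalue of $-\Delta-f'(u)$ is nonnegative. Suppose that it vanishes, with eigenfunction $\varphi>0$. For any $K>0$, the test function $u+Ks\varphi$ gives
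$$e(t+s)\le e(t)+se'(t)-Ks^2\int\varphi+o(s^2)\quad\hbox{as }s\to0^+.$$
Since $K$ is arbitrary, this contradicts the second-order expansion.\qed

\section{Prescribed profiles: proof of Theorem \ref{th1}}

Throughout this section, $d=N-1\ge2$, and $p$ and $\eta$ are fixed. We say that a family of functions defined in a subset of $\R^d$ \emph{copies} $p$ if there are $X_0$, $r>0$, $c$ and $\kappa>0$, the same for the whole family, such that each member $a$ satisfies
$$\big\|\kappa^{-1}\big(a(X_0+r\,\cdot)-c\big)-p\big\|_{C^1(\overline{B_1})}<\eta.$$
This property is unaffected by translations, dilations and increasing affine changes of the values. Since the inequality is strict, it also obeys the following principle.

\smallskip\noindent{\it Transfer principle.} Assume that $\mathcal M$ copies $p$, and that every sequence $a_n\in\mathcal M_n$ has a subsequence converging in $C^1(X_0+r\overline{B_1})$ to a member of $\mathcal M$. Then $\mathcal M_n$ copies $p$ for all large $n$.

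\smallskip
The proof has seven steps. In Step 1, we approximate $p$ by a solution of a linear equation in a half-space. In Step 2, we construct the transition layer. In Step 3, we use it to impose the boundary values of this solution on the minimizers of a model problem. Steps 4 to 6 realize the model problem in a convex domain of $\R^N$, and Step 7 concludes. The parameters of each step are fixed before the next one begins.

\step{Step 1: approximation in a half-space.} Let $\xi_0=(0,-2)\in\R^{d-1}\times\R$. Let $W_*$ be a convex Lipschitz function on $\R^d$ which equals $\Delta p(\cdot-\xi_0)$ in $\xi_0+B_{3/2}$. We claim that there are $\mu>0$ and a function $\psi$, Lipschitz in $\{y\le0\}$, such that
\begin{equation}\label{psi}
\Delta\psi-\mu^2\psi=W_*\ \hbox{ in }\{y<1\}\quad\hbox{and}\quad\|\psi(\xi_0+\cdot)-p\|_{C^1(\overline{B_1})}<\eta/2.
\end{equation}

Let $p_\mu$ solve $\Delta p_\mu-\mu^2p_\mu=\Delta p$ in $B_{3/2}$, with $p_\mu=p$ on the boundary. Then $p_\mu\to p$ in $C^1$ as $\mu\to0$. Fix $\mu$ so that the error in $C^1(\overline{B_1})$ is less than $\eta/4$. Let $G_\mu$ be the decaying fundamental solution of $-\Delta+\mu^2$. The function $G_\mu*W_*$ is Lipschitz, and
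$$\phi=p_\mu(\cdot-\xi_0)+G_\mu*W_*$$
solves $\Delta\phi=\mu^2\phi$ in $\xi_0+B_{3/2}$.

On $K=\xi_0+\overline{B_{5/4}}$, the function $\phi$ is a uniform limit of linear combinations of the functions $G_\mu(\cdot-\xi)$ with $\xi\in\{y>2\}$. This is Runge's classical argument. If a measure $\omega$ on $K$ annihilates these functions, then $G_\mu*\omega$ vanishes in $\{y>2\}$. By analyticity it vanishes in the connected set $\R^d\setminus K$. With a cut-off $\chi\in C^\infty_c(\xi_0+B_{3/2})$ equal to $1$ near $K$, we get
$$\int\phi\,d\omega=\int(G_\mu*\omega)\,(-\Delta+\mu^2)(\chi\phi)=0.$$
By interior estimates, the approximation holds in $C^1(\xi_0+\overline{B_1})$. Subtracting $G_\mu*W_*$ from a close enough approximation gives $\psi$.

\step{Step 2: a transition layer with prescribed output.} The next lemma is the heart of the construction. Although its potential $w$ is convex, the output $\beta$ is an arbitrary function of $x$.

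\begin{lem}\label{lemlayer}
There are constants $m_0>2\beta_*>0$ with the following property. Let $\rho>0$ and $\eps_0>0$, and let $\beta:\overline{B_\rho}\subset\R^{d-1}\to(0,2\beta_*)$ be continuous. Then there are
\begin{itemize}
\item a number $j\ge1$;
\item a Lipschitz function $\Phi$ on $J=[-m_0/j,\,j+1]$, which vanishes on $[-m_0/j,0]$, is positive on $(0,j+1]$ and is nondecreasing near $0$;
\item a convex Lipschitz function $w\ge0$ on $\overline{B_\rho}\times(-\infty,1]$, which vanishes for $y\le-1/2$;
\end{itemize}
such that, for every $x\in\overline{B_\rho}$, every $J$-valued local minimizer $a$ of
\begin{equation}\label{layer}
\int_{-\infty}^1\Big(\frac{a'^2}{2}+\frac{w(x,y)}{j}\,a+\Phi(a)\Big)dy
\end{equation}
with $a(1)=j+1$ satisfies
$$a(y)\le0\quad\hbox{and}\quad|j\,a(y)+\beta(x)|\le\eps_0\quad\hbox{for all }y\le-1/2.$$
\end{lem}

\proof We first choose $w$ by studying a function of the position $Y$ of the layer. We then choose $\Phi$ so that this function governs (\ref{layer}).

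For a bounded function $w\ge0$ of $y$, vanishing for $y\le-1/2$, and for $Y<1$, set
$$E[w](Y)=\int_Y^1w+\frac{1-Y}{2}+\frac1{2(1-Y)},\qquad\Theta[w](Y)=\int_{-\infty}^Y(Y-t)\,w(t)\,dt.$$
Fix a smooth function $g$ on $(-\infty,1]$, with $g''>0$, such that
$$g(y)=\frac1{2(1-y)^2}-\frac12\ \hbox{ for }y\le\frac12,\qquad g(y)<\frac1{2(1-y)^2}-\frac12\ \hbox{ for }\frac12<y<1.$$
Then $E[g_+]$ is decreasing on $(-\infty,0]$, \emph{constant} on $[0,1/2]$, and increasing on $[1/2,1)$. The function $\Theta[g_+]$ is increasing on $[0,1/2]$ and vanishes at $0$. We set
$$2\beta_*=\Theta[g_+](1/2),\qquad m_0=2+2g(1).$$

Choose $\vartheta>0$ so that $|\beta(x)-\beta(x')|\le\eps_0/4$ whenever $|x-x'|\le2\vartheta$. Let $x_1,\dots,x_l$ be a $\vartheta$-net of $\overline{B_\rho}$. Choose disjoint open intervals $I_i\Subset(0,1/2)$ on which $|\Theta[g_+]-\beta(x_i)|\le\eps_0/4$, and functions $\chi_i\in C^\infty_c(I_i)$ with $0\le\chi_i\le1$ and $\max\chi_i=1$. Define
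$$\ell_i(x)=|x_i|^2-2x\cdot x_i-4\rho^2,\qquad H(x,y)=\sum_{i=1}^l\chi_i(y)\,\ell_i(x).$$
The functions $\ell_i$ are affine and at most $-\rho^2$ on $\overline{B_\rho}$, and $\ell_i(x)-\ell_{i'}(x)=|x-x_i|^2-|x-x_{i'}|^2$. For small $\eps>0$, we set
$$w(x,y)=\Big(g(y)-\eps\,\partial_yH(x,y)+\eps^{3/2}|x|^2\Big)_+.$$
The function in parentheses is convex. This is clear where $y\notin\bigcup I_i$. Elsewhere, its Hessian in the direction $(e,t)\in\R^{d-1}\times\R$ is at least
$$(3-C\eps)\,t^2-C\eps\,|e|\,|t|+2\eps^{3/2}|e|^2\ge0.$$
Hence $w$ is convex. For small $\eps$ it vanishes for $y\le-1/2$ and satisfies $w\le1+g(1)$. Writing $E(x,Y)$ and $\Theta(x,Y)$ for the quantities associated with $w(x,\cdot)$, we have $0\le\Theta<m_0$. Since $g$ is bounded below by a positive constant on $\bigcup I_i$, we also have, uniformly in $(x,Y)$,
$$E(x,Y)=E[g_+](Y)+\eps H(x,Y)+O(\eps^{3/2}),\qquad\Theta(x,Y)=\Theta[g_+](Y)+O(\eps).$$

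Suppose that $E(x,Y)\le\min E(x,\cdot)+\eps^{3/2}$. The function $H(x,\cdot)$ attains its minimum $\min_i\ell_i(x)$ at a point where $E[g_+]$ is minimal. Hence
$$H(x,Y)\le\min_i\ell_i(x)+C\sqrt\eps<0.$$
So $Y\in I_i$ for some $i$, and $\ell_i(x)\le H(x,Y)$. This gives $|x-x_i|^2\le\vartheta^2+C\sqrt\eps$. We now fix $\eps$ small enough to conclude that
\begin{equation}\label{select}
E(x,Y)\le\min E(x,\cdot)+\eps^{3/2}\quad\Longrightarrow\quad 0<Y<\frac12\ \hbox{ and }\ |\Theta(x,Y)-\beta(x)|\le\frac{3\eps_0}{4}.
\end{equation}

Given $j$, choose $\Phi$ equal to $0$ on $[-m_0/j,0]$, smooth on $[0,j+1]$, positive on $(0,j+1]$, linear on a right neighborhood of $0$, equal to $1/2$ on $[j,j+1]$, and so large on most of $(0,j)$ that
\begin{equation}\label{thin}
\int_0^j\frac{ds}{\sqrt{2\Phi(s)}}\le\frac1j.
\end{equation}
Let $\sigma=\int_0^j\sqrt{2\Phi}$. We fix $x$, drop it from the notation, and consider a local minimizer $a$. It is of class $C^1$ and globally Lipschitz. We determine its shape from left to right.

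By comparison with functions vanishing on long intervals, $\int_{-\infty}^{-1}\Phi(a)<+\infty$. Hence $a_+\to0$ at $-\infty$. Where $y<-1/2$ and $a$ is positive and small, $a''$ equals the positive constant $\Phi'(0^+)$. Thus $a$ cannot be positive on a half-line, and there are points $y_n\to-\infty$ with $a(y_n)\le0$. Let $Y$ be the largest zero of $a$. Truncating $a$ at $0$ on $(y_n,Y)$ shows that $a\le0$ on $(-\infty,Y]$.

Near $-\infty$, the function $a$ minimizes the Dirichlet integral. It is affine and bounded there, hence constant. The unique minimizer of $\int_{-\infty}^Y(a'^2/2+wa/j)$ which vanishes at $Y$ is
$$a^*(y)=-\frac1j\int_y^Y\!\!\int_{-\infty}^tw(t')\,dt'\,dt.$$
It takes its values in $(-m_0/j,0]$. The constant values of $a$ and $a^*$ near $-\infty$ can be joined over a long interval at an arbitrarily small cost. Therefore $a=a^*$ on $(-\infty,Y]$, and
\begin{equation}\label{output}
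j\,a(y)=-\Theta(Y)\quad\hbox{for }y\le\min(Y,-1/2).
\end{equation}

To the right of $Y$, as long as $a<j+1$, one has $a''=w/j+\Phi'(a)$. Hence $a'>0$ just after $Y$, and $a'^2/2-\Phi(a)$ is nondecreasing while $a'\ge0$. It follows that $a'\ge\sqrt{2\Phi(a)}>0$ persists. In particular $a$ does not reach $j+1$ before $y=1$, since its derivative would vanish at such a point. By (\ref{thin}), $a$ takes the value $j$ at a point $Y'\in(Y,Y+1/j]$.

The energy (\ref{layer}) of $a$ is at least $-C/j$ on $(-\infty,Y)$, at least $\sigma$ on $(Y,Y')$, and at least $E(Y')$ on $(Y',1)$. Here and below, $C$ does not depend on $j$ or $x$. Let $Y_0\in(0,1/2)$ minimize $E$. Consider the competitor which
\begin{itemize}
\item equals $a$ near $-\infty$, then rises linearly to $0$ on a unit interval far to the left, and stays at $0$;
\item rises from $0$ to $j$ according to $a'=\sqrt{2\Phi(a)}$, reaching $j$ at $Y_0$;
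\item is affine on $[Y_0,1]$.
\end{itemize}
Its energy is at most $\sigma+E(Y_0)+C/j$. Hence $E(Y')\le\min E+C/j$. For $j$ large, (\ref{select}) applies to $Y'$. Since $|\Theta(Y)-\Theta(Y')|\le C/j$, the conclusion follows from (\ref{output}).\qed

\step{Step 3: a model problem in a large cylinder.} We now let the layer vary slowly in $x$, and we use its output as Dirichlet data for (\ref{psi}).

\begin{lem}\label{lemmodel}
There are a bounded cylinder $Z=B_\ell\times(-\ell,1)\subset\R^d$, a compact interval $J$, a convex Lipschitz function $W$ on $\overline Z$ and a Lipschitz function $\widetilde\Phi$ on $J$ with the following property. The family of the $J$-valued local minimizers of
$$\int_Z\Big(\frac{|\nabla a|^2}{2}+Wa+\widetilde\Phi(a)\Big)$$
which are continuous up to the face $B_\ell\times\{1\}$ and equal to $\max J$ on it, copies $p$.
\end{lem}

\proof Let $R$ be a large number, to be fixed below. Since $\psi$ grows at most linearly, we may assume that
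\begin{equation}\label{small}
R^{-2}|\psi|<\beta_*\quad\hbox{in }\overline{B_{2R}}\cap\{y\le0\}.
\end{equation}
Apply Lemma \ref{lemlayer} with $\rho=2R$, $\eps_0=R^{-3}$ and $\beta=\beta_*-R^{-2}\psi(\cdot,0)$. This gives $j$, $J$, $\Phi$ and $w$. For large $L$, set $\ell=2RL$ and
$$W(X)=\frac{w(x/L,y)}{j}+\frac{W_*(X/L)}{jR^2L^2},\qquad\widetilde\Phi(s)=\Phi(s)+\frac{\mu^2}{2L^2}\Big(s+\frac{\beta_*}{j}\Big)^2.$$
The function $W$ is convex. Let $a$ be any member of the family in the statement. Let
$$\mathcal U=\big\{\xi=(\xi',\xi_d)\in\R^d;\ |\xi|<R,\ \xi_d<-1/L\big\}.$$
We claim that, as $L\to+\infty$, uniformly with respect to $a$,
\begin{equation}\label{local}
\sup_{L\overline{\mathcal U}}a\le o(1)\quad\hbox{and}\quad\sup_{|\xi'|\le R}|j\,a(L\xi',-1)+\beta(\xi')|\le R^{-3}+o(1).
\end{equation}

Indeed, take $L_n\to+\infty$, corresponding minimizers $a_n$, and points $(x_n,y_n)$ with $x_n/L_n\to\xi'\in\overline{B_R}$ and $-RL_n\le y_n\le-1$. If $y_n$ is bounded, the functions $a_n(x_n+\cdot,\cdot)$ converge along a subsequence to a local minimizer in $\{y<1\}$, with boundary value $j+1$, for the potential $w(\xi',y)s/j+\Phi(s)$. Lemmas \ref{lem1d} and \ref{lemlayer} give both bounds for this limit. If $y_n\to-\infty$, the functions $a_n(x_n+\cdot,y_n+\cdot)$ converge along a subsequence to a local minimizer in $\R^d$ for the potential $\Phi$. This limit is nonpositive by Lemma \ref{lem1d}. This proves (\ref{local}).

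For large $L$, the values of $a$ in $L\overline{\mathcal U}$ are therefore at most $1/j$, and they lie in an interval on which $\Phi$ is nondecreasing. Define
$$\omega(\xi)=R^2\big(j\,a(L\xi)+\beta_*\big),\qquad\xi\in\overline{\mathcal U}.$$
Where $\omega>\psi$, we have $a>-m_0/j$ by (\ref{small}). Downward variations of $a$ are then admissible, and they give $\Delta\omega-\mu^2\omega\ge W_*$. Where $\omega<\psi$, we have $a<0$, and upward variations give the reverse inequality. By (\ref{psi}), $|\omega-\psi|$ is thus a subsolution for $\Delta-\mu^2$ in $\mathcal U$.

By (\ref{local}), $|\omega-\psi|\le2/R$ on the flat part of $\partial\mathcal U$ for large $L$. On the spherical part, $|\omega-\psi|\le CR^2$, with $C$ depending only on $m_0$. The maximum principle yields
$$|\omega-\psi|\le\frac2R+2CR^2e^{-\mu R/\sqrt d}\sum_{i=1}^d\cosh(\mu\xi_i)\quad\hbox{in }\mathcal U.$$
In $\xi_0+B_{3/2}$, the right-hand side tends to $0$ as $R\to+\infty$. For large $R$ we thus have $-m_0/j<a<0$ at the corresponding points, so that $\omega-\psi$ solves $\Delta v=\mu^2v$ in this ball. We fix $R$ so large that interior estimates give $\|\omega-\psi\|_{C^1(\xi_0+\overline{B_1})}<\eta/2$, and we then fix $L$. The lemma follows from (\ref{psi}).\qed

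Adding a constant to $a$, we assume from now on that $J=[0,T_0]$. We write $\Phi$ instead of $\widetilde\Phi$, and we extend $W$ to a convex Lipschitz function on $\R^d$.

\step{Step 4: realization of the face $\{y=1\}$ as a free boundary.} We next remove the inhomogeneous boundary condition.

\begin{lem}\label{lemadd}
There are a bounded convex domain $D\subset\R^d$ and a Lipschitz extension of $\Phi$ to $[0,+\infty)$ such that the family of the minimizers of
\begin{equation}\label{add}
\int_D\Big(\frac{|\nabla a|^2}{2}+Wa+\Phi(a)\Big),\qquad 0\le a\in H^1_0(D),
\end{equation}
copies $p$.
\end{lem}

\proof We first construct a minimizer with a dead core. Let
$$D_*=\big\{X\in\R^d;\ 0<X_1<1,\ |X_2|<X_1/2,\ |X_i|<1\hbox{ for }i\ge3\big\}.$$
Let $\Psi$ be Lipschitz on $[0,+\infty)$, with $\Psi(s)=s$ on $[0,1]$, and so negative on $[2,+\infty)$ that $\int_{D_*}(|\nabla v|^2/2+\Psi(v))$ takes negative values on the nonnegative functions of $H^1_0(D_*)$. Replace $\Psi(s)$ by $\Psi(s)-ts$, where $t\in(0,1)$ is a point of differentiability of the minimal energy. As in Lemma \ref{lemgeneric}, the minimizer $v$ is then unique. It is nonzero and continuous on $\overline{D_*}$. In $\{v<1\}$ it solves the obstacle problem
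$$\Delta v=c_*\mathbf 1_{\{v>0\}},\qquad c_*=1-t.$$

Let $\varrho=(X_1^2+X_2^2)^{1/2}$. The opening of $D_*$ along the edge $\{\varrho=0\}$ is less than $\pi/2$. Near this edge $v$ is subharmonic. Comparison with the positive harmonic function of a slightly wider wedge gives $v\le C\varrho^\gamma$, with $\gamma>2$. On the other hand, suppose that $v(X)>0$ with $s=\varrho(X)$ small. The maximum principle for $v-c_*|\cdot-X|^2/(2d)$ in $\{v>0\}\cap(X+B_s)$ gives $\sup_{X+B_s}v\ge c_*s^2/(2d)$. These two bounds are incompatible for small $s$, so $v$ vanishes near the edge.

Slide a small ball inside $D_*$, from this dead core toward a point where $v>0$. We obtain a point $X_*\in D_*\cap\partial\{v>0\}$ at which $\{v=0\}$ contains a tangent ball. We use Caffarelli's theorem \cite{Ca1,Ca2}: near a free boundary point of the obstacle problem at which the coincidence set $\{v=0\}$ has positive density, this set is the subgraph of a $C^1$ function in suitable orthonormal coordinates.

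Let $Z'$ be the $3$-neighborhood of $Z$. For every $n\ge1$, a rigid motion and a large dilation about $X_*$ transform $(D_*,\Psi,v)$ into a triple $(D_n,\Psi_n,v_n)$ of the same kind, with $\Psi_n(s)=c_ns$ on $[0,1]$, $c_n>0$, $Z'\Subset D_n$ and
$$v_n>0\ \hbox{ in }\overline{Z'}\cap\{y\ge1+1/n\},\qquad v_n=0\ \hbox{ in }\overline{Z'}\cap\{y\le1-1/n\}.$$
For $\Lambda>0$, extend $\Phi$ by
$$\Phi(s)=\Phi(T_0)+\Lambda^2\,\Psi_n\big((s-T_0)/\Lambda\big)\quad\hbox{for }s\ge T_0,$$
and let $a$ minimize (\ref{add}) in $D_n$. The function $a/\Lambda$ is a minimizer for the potential $Ws/\Lambda+\Lambda^{-2}\Phi(\Lambda s)$. As $\Lambda\to+\infty$, this potential converges to $\Psi_n$ with uniform Lipschitz bounds, and $a/\Lambda$ stays bounded by the maximum principle. By compactness and by uniqueness of $v_n$, we get $a/\Lambda\to v_n$ uniformly on $\overline{Z'}$.

We can thus fix $\Lambda=\Lambda_n$ such that every minimizer $a$ satisfies
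\begin{equation}\label{sides}
a>T_0\ \hbox{ in }Z'\cap\{y\ge1+1/n\},\qquad a\le T_0\ \hbox{ in }Z\cap\{y\le1-2/n\}.
\end{equation}
The first inequality is immediate. For the second one, note that $\Delta a\ge c_n\Lambda/2$ in $\{T_0<a<T_0+\Lambda\}$ for large $\Lambda$. If $a(X)>T_0$ at a point $X$ of the second set, the maximum principle gives, as above,
$$\sup_{X+B_{1/n}}a\ge T_0+\frac{c_n\Lambda}{4dn^2}.$$
This contradicts the convergence $a/\Lambda\to0$ in $Z'\cap\{y\le1-1/n\}$.

Let $a_n$ be any minimizer for these data. By (\ref{sides}), it is a $J$-valued local minimizer of the functional of Lemma \ref{lemmodel} in $Z\cap\{y<1-2/n\}$. Along a subsequence, $a_n$ converges in $C^1_{loc}(Z)$ to a local minimizer in $Z$. Moreover, $|\Delta a_n|\le C$ in $Z'\cap\{a_n<T_0\}$, with $C$ independent of $n$. The function $(T_0-a_n)_+$ is at most $T_0$ and vanishes for $y\ge1+1/n$, so a barrier in half-balls gives
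$$(T_0-a_n)_+\le C\,(1+1/n-y)\quad\hbox{in }Z.$$
The limit therefore takes the value $T_0$ continuously on the top face. By Lemma \ref{lemmodel} and the transfer principle, $D=D_n$ has the required property for large $n$.\qed

\step{Step 5: from linear to quadratic potentials.} We claim that there are a bounded convex domain $D'\subset\R^d$, a $C^\infty$ convex function $V$ on $\R^d$ with $V\ge1$ in $D'$, and a $C^\infty$ function $\Gamma$ on $[0,+\infty)$ with
$$\Gamma(0)=0,\qquad\Gamma'(0)>0,\qquad\Gamma'\hbox{ compactly supported},$$
such that the family of the minimizers of
\begin{equation}\label{mult}
\int_{D'}\Big(\frac{|\nabla A|^2}{2}+\frac{VA^2}{2}-\Gamma(A)\Big),\qquad0\le A\in H^1_0(D'),
\end{equation}
copies $p$.

Let $D'=D+B_1$. Adding a constant to $W$ and subtracting the corresponding linear function from $\Phi$, we may assume that $W\ge1$ in $D'$. Take first $T=e^\Lambda$ and
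$$V=\frac WT,\qquad\Gamma(s)=-\frac{\Lambda^2}{2}(1-s)_+^2-\frac1{T^2}\,\Phi\big(T(s-1)_+\big).$$
Under the substitution $A=1+b/T$, the functional (\ref{mult}) multiplied by $T^2$ becomes, up to a constant, the functional of Lemma \ref{lemcollar} with $R=1$ and $\F(X,s)=Ws+\Phi(s_+)$. By Lemmas \ref{lemcollar} and \ref{lemadd} and the transfer principle, its minimizers copy $p$ for large $\Lambda$. We fix such a $\Lambda$. Note that $\Gamma'(0)=\Lambda^2>0$.

It remains to regularize. Let $K$ be the Lipschitz constant of $\Gamma$. Whenever $V\ge0$ and $|\Gamma'|\le K+1$, the minimizers of (\ref{mult}) satisfy $-\Delta A\le K+1$ in $\{A>0\}$. They are thus bounded by a constant $T_1$ depending only on $K$ and $D'$. By compactness and the transfer principle, we may mollify $V$ and $\Gamma$ and cut off $\Gamma'$ beyond $T_1+1$, keeping $V\ge0$ and $\Gamma'(0)>0$.

Finally, let $q$ be smooth and constant for large $s$, with $q(s)\le s^2/2$ and with equality on $[0,T_1]$. Replacing $(V,\Gamma)$ by $(V+1,\Gamma-\Gamma(0)+q)$ adds to the functional a constant and a nonnegative term which vanishes on the minimizers. The set of minimizers is unchanged, and the claim follows.

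\step{Step 6: flat convex domains of $\R^N$.} Let $I=(-\pi/2,\pi/2)$ and define
$$G(s)=\frac s2\int_0^{\pi/2}\Gamma'(s\sin\theta)\,d\theta\qquad(s\ge0).$$
This is the solution of Schl\"omilch's integral equation (see \cite{WW}):
\begin{equation}\label{schl}
\frac2\pi\int_IG(s\cos\zeta)\,d\zeta=\Gamma(s).
\end{equation}
Indeed, for $\Gamma(s)=s^k$ this is Wallis' identity $\int_0^{\pi/2}\sin^{k-1}\int_0^{\pi/2}\sin^k=\pi/(2k)$, and the general case follows by polynomial approximation in $C^1$. We have
$$G'(s)=\frac12\int_0^{\pi/2}\gamma(s\sin\theta)\,d\theta,\qquad\gamma(t)=(t\,\Gamma'(t))'.$$
Hence $G'$ and $G''$ are bounded, and $G'(0)=\pi\Gamma'(0)/4>0$. For small $\delta>0$, set
$$f_\delta(s)=s+\delta^2G'(s),\qquad h=1-\frac{\delta^2V}{2},\qquad\Omega_\delta=\Big\{(X/\delta,z);\ X\in D',\ |z|<\frac\pi2\,h(X)\Big\}.$$
The domain $\Omega_\delta$ is convex because $h$ is concave. Moreover $0<f_\delta(0)\le C\delta^2$ and $|f'_\delta-1|\le C\delta^2$.

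Since $V\ge1$, the domain $\Omega_\delta$ lies in the slab $|z|<z_\delta=\frac\pi2(1-\delta^2/2)$, where the first eigenvalue of $-\Delta$ exceeds $1$. So the energy is coercive. Comparison with $C\delta^2(\cos z/\cos z_\delta-1)$ gives
\begin{equation}\label{bound}
0<u\le C,
\end{equation}
with $C$ independent of $\delta$. This bound holds for every solution of (\ref{pb}) in a subdomain of the slab, as soon as $f\le f_\delta+\delta^2$.

\begin{lem}\label{lemthin}
Let $u_\delta$ minimize the energy associated with $f_\delta$ in $\Omega_\delta$. Any sequence $\delta\to0$ has a subsequence along which $X\mapsto u_\delta(X/\delta,0)$ converges in $C^1_{loc}(D')$ to a minimizer of $(\ref{mult})$.
\end{lem}

\proof For $u\ge0$, write $U(X,\zeta)=u(X/\delta,h(X)\zeta)$ on $D'\times I$. Then $\delta^{d-2}\E(u)$ equals
\begin{equation}\label{resc}
\int_{D'\times I}h\,\Big(\frac12\Big|\nabla_XU-\zeta U_\zeta\frac{\nabla h}{h}\Big|^2+\frac{U_\zeta^2-U^2}{2\delta^2h^2}+\frac{h^{-2}-1}{2\delta^2}\,U^2-G(U)\Big).
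\end{equation}
Here $\nabla h=O(\delta^2)$, and $(h^{-2}-1)/\delta^2\to V$ uniformly. For $u=u_\delta$, decompose $U=A_\delta(X)\cos\zeta+U^\perp$, with $U^\perp(X,\cdot)$ orthogonal to $\cos\zeta$ in $L^2(I)$. The second Dirichlet eigenvalue of $I$ is $4$, so
\begin{equation}\label{gap}
\int_I(U_\zeta^2-U^2)\,d\zeta=\int_I\big((U^\perp_\zeta)^2-(U^\perp)^2\big)\,d\zeta\ge\frac34\int_I(U^\perp_\zeta)^2d\zeta\ge3\int_I(U^\perp)^2d\zeta.
\end{equation}
The minimal energy is nonpositive and (\ref{bound}) holds. Hence $U$ is bounded in $H^1_0(D'\times I)$ and $\|U^\perp\|_{L^2}=O(\delta)$. Along a subsequence, $U\to A(X)\cos\zeta$ weakly in $H^1$ and strongly in $L^2$, with $0\le A\in H^1_0(D')$.

By (\ref{gap}) and (\ref{schl}), the lower limit of (\ref{resc}) is at least $\pi/2$ times the value of (\ref{mult}) at $A$. On a test function $\widetilde A(X)\cos\zeta$ with $\widetilde A\ge0$, the second term of (\ref{resc}) has zero integral, and (\ref{resc}) converges to $\pi/2$ times the value of (\ref{mult}) at $\widetilde A$. So $A$ is a minimizer.

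To improve the convergence, fix $D''\Subset D'$ and use the variables $(X',\zeta)$, with $X'=X/\delta$. By (\ref{bound}) and Schauder estimates up to the top and bottom boundaries, $U$ is bounded in $C^2$ on $(D''/\delta)\times\overline I$. On this set, the equation for $u_\delta$ therefore reads
$$\Delta_{X'}U+U_{\zeta\zeta}+U=\delta^2\varrho_\delta,\qquad|\varrho_\delta|\le C.$$
Projecting on $\cos\zeta$ shows that $\Delta_XA_\delta$ is bounded in $D''$. Hence $A_\delta\to A$ in $C^1_{loc}(D'')$.

The function $U^\perp$ solves an equation of the same form. By (\ref{gap}), the bounded function $e(X')=\int_I(U^\perp)^2d\zeta$ satisfies
$$\frac12\,\Delta_{X'}e\ge3e-C\delta^2\sqrt e\ge2e-C\delta^4.$$
The maximum principle gives $e\le C\delta^4$ when $X$ stays in a compact subset of $D''$. Elliptic estimates then give $|U^\perp|+|\nabla_{X'}U^\perp|\le C\delta^2$ there, and thus $|\nabla_XU^\perp|\le C\delta$. This completes the proof.\qed

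\step{Step 7: conclusion.} By Step 5, Lemma \ref{lemthin} and the transfer principle, we can fix $\delta$ so that the traces on $\{z=0\}$ of all minimizers in $\Omega_\delta$ copy $p$. We may also assume that $f_\delta(0)<\eta$ and $|f'_\delta-1|\le\eta$.

Approximate $\Omega_\delta$ from inside by $C^\infty$ uniformly convex domains $\Omega^n$ (see \cite[Section 3.4]{Sc}). Taking the Minkowski average of each domain with its reflection, we may assume that they are symmetric in $z$. By Lemma \ref{lemgeneric}, there are positive numbers $t_n\to0$ such that the energy associated with $f_\delta+t_n$ in $\Omega^n$ has a unique minimizer $u_n$, which is strictly stable. These functions are uniformly bounded by (\ref{bound}). Along subsequences, they converge in $C^1_{loc}(\Omega_\delta)$ to minimizers in $\Omega_\delta$. For large $n$, the domain $\Omega^n$ and the function $f_\delta+t_n$ therefore satisfy (i) and (ii). This proves Theorem \ref{th1}.\qed

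\section{Nearly round domains and topology of the level sets}

\noindent{\bf Proof of Theorem \ref{th2}.} Let $\Omega_0$, $f_0$ and $u_0$ be given by Theorem \ref{th1}. Set $\widehat f(s)=f_0(\min(s_+,\max u_0))$ for $s\in\R$, and $\widehat F(s)=\int_0^s\widehat f$. Since $f_0$ is increasing, replacing $f_0$ by $\widehat f$ does not lower the energy of any function, and it does not change that of $u_0$. Hence $u_0$ is also the unique minimizer for $\widehat f$.

Let $R=1/\tau$ and $T=e^{\Lambda R}$, and define
$$f^\Lambda(s)=\widehat f(s-T)+\Lambda^2(T-s)_+\qquad(s\ge0).$$
This function is positive, bounded and Lipschitz. If $u$ minimizes the corresponding energy in $\Omega_0+B_R$, then $b=u-T$ minimizes the functional of Lemma \ref{lemcollar} with $D=\Omega_0$, $\F=-\widehat F$ and $W=0$. Hence $u-T\to u_0$ in $C^1_{loc}(\Omega_0)$ as $\Lambda\to+\infty$. For large $\Lambda$, the traces on $\{z=0\}$ of all these minimizers thus copy $p$.

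Fix such a $\Lambda$. Approximate $f^\Lambda$ uniformly by smooth positive bounded functions, and add to them small constants given by Lemma \ref{lemgeneric}. As in Step 7, we obtain (i) and (ii) in $\Omega_0+B_R$. A dilation by the factor $\tau$ gives the result in $B_1+\tau\Omega_0$.\qed

\noindent{\bf Proof of Theorem \ref{th3}.} Let $d=N-1$. After a similarity, we may assume that $M^+=M$ is contained in $B_1\cap\{X_1<0\}$. Let $M^-$ be a union of $m$ disjoint closed balls in $B_1\cap\{X_1>0\}$. Solve
$$\Delta p^\pm=X_1\ \hbox{ in }{\rm int}(M^\pm),\qquad p^\pm=0\ \hbox{ on }\partial M^\pm.$$
Then $\pm p^\pm>0$ in ${\rm int}(M^\pm)$, and $\nabla p^\pm\neq0$ on $\partial M^\pm$ by Hopf's lemma. Fix $\eps>0$ so small that $\nabla p^\pm$ does not vanish in $\{|p^\pm|\le2\eps\}$. The sets $\{\pm p^\pm\ge t\}$ are then isotopic to $M^\pm$ for $0\le t\le2\eps$.

Let $K^\pm=\{\pm p^\pm\ge\eps/2\}$. The compact set $K^+\cup K^-$ has connected complement. The function equal to $p^\pm\mp\eps-X_1^3/6$ in ${\rm int}(M^\pm)$ is harmonic near this set. By Runge's theorem for harmonic functions \cite[Section 2.6]{AG}, applied on a slightly larger set of the same form, it is a limit of harmonic polynomials in $C^1(K^+\cup K^-)$. Hence there is a polynomial $p$ with $\Delta p=X_1$ which is as close as we wish to $p^\pm\mp\eps$ in $C^1(K^\pm)$.

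Since $\Delta p$ is affine, Theorems \ref{th1} and \ref{th2} apply to $p$, with $\eta$ as small as we like. Let
$$\widetilde u=\frac{u(X_0+r\,\cdot\,,0)-c}{\kappa},\qquad S_0=\{\widetilde u>0\}\subset\R^d,$$
where $u$ is extended by $0$. By (\ref{copy}), $\widetilde u<0$ on $\partial K^+$, and $S_0\cap K^+$ is isotopic to ${\rm int}(M)$. Likewise $\widetilde u>0$ on $\partial K^-$, and each of the $m$ components of $K^-$ contains a point where $\widetilde u<0$. In particular $c>0$, and $S_0$ is bounded.

Thus $S_0\cap K^+$ is a union of components of $S_0$. Moreover, the complement of $S_0$ in the sphere $\R^d\cup\{\infty\}$ splits into $m+1$ disjoint nonempty closed sets. By Alexander duality, $b_{d-1}(S_0)\ge m$.

The domain $\Omega$ is convex and symmetric in $z$. By the method of moving planes \cite{GNN}, $u$ is even in $z$ and strictly decreasing in $|z|$. The set $S=\{u>c\}$ is therefore of the form $\{(X,z);\ X\in X_0+rS_0,\ |z|<Z(X)\}$, with $Z$ continuous and positive. It is homeomorphic to $S_0\times(-1,1)$, which proves (a) and (b).

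For the last assertion, let $M$ be the union of $m$ balls and of $m$ tubular neighborhoods of round $i$-dimensional spheres for each $i=1,\dots,d-2$, all lying far apart. The complement of $M$ is connected, since these spheres have codimension at least two. Then (a) gives $b_i(S)\ge m$ for $i\le N-3$, and (b) gives it for $i=N-2$.\qed

\end{document}
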